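# Effective adjunction for rationally connected fibres, and the limits of Kawamata's positivity theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the effective adjunction conjecture of Prokhorov and Shokurov for log canonical fibrations with rationally connected fibres, in every dimension. We reduce the general conjecture to irreducible Calabi–Yau and irreducible symplectic fibres without boundary. We also disprove the b-semiampleness conjecture for sub-pairs, which is the generality of Kawamata's positivity theorem. In particular, the ample perturbation in Fujino's 1999 theorem cannot be removed.

## 1. Introduction

We work over $\mathbb C$. A contraction is a projective morphism $f:X\to Z$ of normal quasi-projective varieties with $f_*\mathcal O_X=\mathcal O_Z$. Suppose that $K_X+B\sim_{\mathbb Q,Z}0$ and that $(X,B)$ is sub-lc over the generic point of $Z$. The canonical bundle formula reads
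$$K_X+B\sim_{\mathbb Q}f^*(K_Z+B_Z+M_Z),$$
where $B_Z$ is the discriminant and $M_Z$ is the trace of the moduli b-divisor $\mathbf M$. For elliptic surfaces, Kodaira's formula gives $12M_Z\sim j^*\mathcal O(1)$.

Kawamata's positivity theorem [Ka] says that $\mathbf M$ is nef on a suitable model. It allows $B$ to have negative coefficients, subject to a rank one condition. Fujino [Fu99] used it to construct a klt boundary on $Z$ after adding a small ample divisor, and asked whether this perturbation is needed for klt pairs. Ambro [Am05] showed that it is not. Two conjectures ask how much more of Kodaira's formula survives.

* **(S) Semiampleness** ([Fu15, Conjecture 3.9], [Fu18, Conjecture 1.4]). Under the rank one condition, some multiple of $\mathbf M$ is b-free.
* **(E) Effective adjunction** ([PS, Conjecture 7.13.3]). If $B$ is effective on the generic fibre, then $m\mathbf M$ is b-free for an $m$ depending only on the dimension and the horizontal coefficients of $B$.

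### Previous results

Bakker, Filipazzi, Mauri and Tsimerman [BFMT] proved (S) when $B$ is effective on the generic fibre. Hu, Liu and Shen [HLS] gave a second proof. Without effectivity, (S) is known when the base is a curve [Am04, FFL].

To our knowledge, (E) was known in the following cases:

* relative dimension one [PS] and two [Fi, ABB+, EFGMS], and some cases of relative dimension three [FX];
* abelian fibres, and primitive symplectic fibres with bounded $b_2$ [EFGMS];
* klt generic fibres with big boundary ([BFMT, Corollary 7.8], [HLS]), where the fibres form a bounded family.

### New results

Throughout, $\Phi\subset[0,1]\cap\mathbb Q$ is a set satisfying the descending chain condition (DCC).

**Theorem A.** *There is $m=m(d,\Phi)$ with the following property. Let $f:X\to Z$ be a contraction with $K_X+B\sim_{\mathbb Q,Z}0$. Suppose that its generic fibre $(F,B_F)$ is an lc pair of dimension $d$ with coefficients in $\Phi$. If $F$ is rationally connected, then $m(K_F+B_F)\sim0$ and $m\mathbf M$ is b-free.*

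This includes all Fano type fibrations with lc boundary. The fibres in Theorem A are not bounded, even birationally. Indeed, every klt Fano threefold carries such a boundary for one fixed $\Phi$ [Bi19], and these threefolds are birationally unbounded [Lin].

Theorem A gives uniform versions of Fujino's problem and of Kawamata's subadjunction.

**Corollary B.** *There are $m$ and a DCC set $\Psi$, depending only on $n$ and $\Phi$, with the following property. Let $(X,B)$ be lc of dimension at most $n$, with coefficients in $\Phi$. Let $f:X\to Z$ be a contraction with rationally connected general fibre and $K_X+B\sim_{\mathbb Q,Z}0$. Then there is an lc pair $(Z,\Delta)$ with coefficients in $\Psi$ such that*
$$m(K_X+B)\sim mf^*(K_Z+\Delta).$$
*If every lc centre of $(X,B)$ dominates $Z$, we can take $(Z,\Delta)$ klt.*

**Corollary C.** *There is a DCC set $\Psi=\Psi(n,\Phi)$ with the following property. Let $(X,B)$ be a quasi-projective lc pair of dimension $n$ with coefficients in $\Phi$. Let $W$ be an lc centre, and suppose that $X$ is of klt type near the generic point of $W$. Then on the normalisation $W^\nu$ we have*
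$$(K_X+B)|_{W^\nu}\sim_{\mathbb Q}K_{W^\nu}+\Delta$$
*for an lc pair $(W^\nu,\Delta)$ with coefficients in $\Psi$. If $W$ is minimal, we can take this pair klt.*

For arbitrary fibres, the maximal rationally connected (MRC) quotient of $F$ has a model $R$ over $\mathbb C(Z)$ with canonical singularities and $K_R\sim_{\mathbb Q}0$ (Theorem 4.3). Geometrically, $R$ has a quasi-étale cover that is a product of an abelian variety and of irreducible Calabi–Yau and irreducible symplectic varieties [HP]. We call varieties of the last two kinds *irreducible factors*.

**Theorem D.** *Fix $k$. Assume (E) for fibrations without horizontal boundary whose geometric generic fibre is an irreducible factor of dimension at most $k$. Then Theorem A remains true, with $m=m(d,\Phi,k)$, if rational connectedness is replaced by the condition that the irreducible factors of some such model $R$ have dimension at most $k$. In particular:*

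1. *(E) holds unconditionally if these factors are surfaces. For example, it holds if the MRC quotient has dimension at most two or is birational to an abelian variety.*
2. *(E) holds in full if, in each dimension at least three, irreducible Calabi–Yau varieties are birationally bounded (in the sense of Proposition 6.2) and irreducible symplectic varieties have bounded $b_2$.*

We do not prove (E) for arbitrary irreducible factors. By Theorem D, they are the only remaining case.

Our last result disproves (S), in the smallest possible dimension.

**Theorem E.** *There are a contraction $f:X\to S$ from a smooth projective threefold to a smooth projective surface, and a log smooth sub-klt pair $(X,\Delta)$, such that*
$$f_*\mathcal O_X(\lceil-\Delta\rceil)=\mathcal O_S,\qquad K_X+\Delta\sim_{\mathbb Q}f^*(K_S+M_S),$$
*the discriminant on $S$ is zero, $\mathbf M$ descends to $S$, and $M_S$ is nef with $\kappa(S,M_S)=-\infty$.*

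*In particular, no effective $\mathbb Q$-divisor $B$ satisfies $K_X+\Delta\sim_{\mathbb Q}f^*(K_S+B)$. So [Fu99, Theorem 0.2] is false for $\epsilon=0$.*

### Method and credit

For Theorem A, we pass to a crepant model with a Mori fibre structure whose fibres are bounded. We push the boundary down to the base in many different ways. We then recover $\mathbf M$ as the maximum of the resulting moduli parts. The lc case is never reduced to lc centres, which may be Calabi–Yau varieties for which (E) is unknown.

Induction through Mori fibre spaces was used for these conjectures by Filipazzi [Fi] and Z. Li [Li]. Extracting lc places to reach an $\epsilon$-lc model comes from the theory of complements [PS, Bi19]. Section 3 is an lc version of the bounded family argument of [BFMT, HLS]. Our notation is modelled on the weight function of [MN].

The index bound in Theorem A is due to Birkar in the klt case [Bi23]. A general index theorem is announced in [OAI]; we do not use it.

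## 2. The moduli part as a function on valuations

The fields $K,K',L$ below are finitely generated over $\mathbb C$. Since $\bar K\simeq\mathbb C$ abstractly, theorems about complex varieties apply over $\bar K$. Varieties over $K$ are geometrically integral. The terms "uniruled" and "rationally connected" refer to a resolution over $\bar K$. We write $A_{X,B}$ for log discrepancy.

A *log Calabi–Yau (log CY) pair over $K$* is a projective lc pair $(F,B)$ over $K$ with $B\ge0$ and $K_F+B\sim_{\mathbb Q}0$.

Let $\operatorname{Val}(K)$ be the set of valuations $c\operatorname{ord}_P$, where $c\in\mathbb Q_{>0}$ and $P$ is a prime divisor on a normal complex model of $K$. The restriction of such a valuation to a subfield is trivial or of the same kind.

A *form of weight $r$* on $L/K$ is a nonzero element of $(\det\Omega_{L/K})^{\otimes r}$. Forms of equal weight on $L/K'$ and $K'/K$ multiply to a form on $L/K$. For a form $\theta$ of weight $r$ on $K/\mathbb C$, put
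$$A_\theta(c\operatorname{ord}_P)=c\left(1+\tfrac1r\operatorname{ord}_P\theta\right).$$

A *volume form* of a sub-lc pair $(F,B)$ over $K$ is a form $\omega$ on $L/K$, where $L=K(F)$, of some weight $r$ and with $\operatorname{div}_F\omega=-rB$. For $v\in\operatorname{Val}(K)$, define
$$\mu_\omega(v)=\inf\{A_{\omega\theta}(w): w\in\operatorname{Val}(L),\ w|_K=v\}-A_\theta(v).\tag{2.1}$$
This is independent of $\theta$. The infimum is an lc threshold, so it is attained on a log resolution. We have $\mu_{\omega^k}=\mu_\omega$, and $\mu_{a\omega}(v)=\mu_\omega(v)+v(a)/r$ for $a\in K^*$.

Suppose that $(F,B_F)$ is the generic fibre of $f:(X,B)\to Z$, with $K_X+B\sim_{\mathbb Q,Z}0$. A rational function with vertical divisor comes from $Z$. Hence $\frac1r\operatorname{div}(\omega\theta)+B=f^*N$ for a $\mathbb Q$-Cartier divisor $N$. For $v$ with centre on $Z$, this gives
$$\min_{w|_K=v}A_{X,B}(w)=A_\theta(v)+\mu_\omega(v)-v(N).\tag{2.2}$$
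For $v=\operatorname{ord}_P$, the left side is one minus the discriminant coefficient of $P$. So $\mu_\omega(\operatorname{ord}_P)$ is the coefficient of $P$ in $\mathbf M$. As usual, we normalise $\mathbf M$ by taking $\omega$ of minimal weight.

Let $\mu$ be a positive multiple of $\mu_\omega$. Call $\mu$ *free* if there are finitely many $a_i\in K^*$ with
$$\mu(v)=\max_i\,(-v(a_i))\quad\text{for all }v.$$
Equivalently, $\mu$ is given by a base point free Cartier divisor on a projective model of $K$. Let $H^0(\mu)$ be the space of $a\in K$ with $v(a)+\mu(v)\ge0$ for all $v$. It is finite-dimensional.

**Definition 2.1.** A positive integer $m$ is an *adjunction index* of a log CY pair $(F,B)$ if the pair has a volume form $\omega$ of weight $m$ and $m\mu_\omega$ is free.

The choice of $\omega$ does not matter. Multiples of adjunction indices are adjunction indices. Crepant birational pairs have the same adjunction indices. Conjecture (E) asks for a common adjunction index.

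**Lemma 2.2.**

(a) *Suppose that for each $v$ some $a\in H^0(\mu)$ satisfies $v(a)=-\mu(v)$. Then $\mu$ is free.*

(b) *Let $K'/K$ and $L'/LK'$ be finite extensions, and let $\omega'$ be the pullback of $\omega$ to $L'/K'$. Then $\mu_{\omega'}(v')=\mu_\omega(v'|_K)$.*

*Proof.* For (a), take the $a_i$ to be a basis of $H^0(\mu)$.

For (b), the Hurwitz formula says that the functions $A$ commute with restriction along finite extensions. The fields $L$ and $K'$ are linearly disjoint over $K$. So $v'$ and any $w$ lying over $v'|_K$ have a common extension to $L'$. Hence the two infima agree. ∎

We use the following theorems.

* **(Q1)** [BFMT, Theorem 1.5]. Every log CY pair has an adjunction index. This is (S) for effective generic boundary.
* **(Q2)** [Bi21]. Given $d$ and $\epsilon>0$, there are $l$ and $V$ such that every $\epsilon$-lc Fano variety $F$ of dimension $d$ has $-lK_F$ very ample and $(-K_F)^d\le V$.
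* **(Q3)** [HMX]. In fixed dimension, lc thresholds of effective Cartier divisors with respect to lc pairs with coefficients in $\Phi$ satisfy the ascending chain condition. Only finitely many elements of $\Phi$ occur in log CY pairs of that dimension with coefficients in $\Phi$.
* **(Q4)** [Bi23, Corollary 1.8]. There is $I=I(d)$ such that $IK_G\sim0$ for every rationally connected projective klt variety $G$ with $\dim G\le d$ and $K_G\sim_{\mathbb Q}0$.
* **(Q5)** [BCHM] and its standard consequences. Lc pairs have $\mathbb Q$-factorial dlt modifications. Over a klt pair, any set of exceptional divisors of log discrepancy less than one is the set of exceptional divisors of some $\mathbb Q$-factorial model. If $F$ is $\mathbb Q$-factorial klt and $K_F$ is not pseudo-effective, some $K_F$-MMP ends with a Mori fibre space.

The statements in (Q5) hold over $K$, by spreading out and using their relative versions.

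## 3. Base change and bounded families

**Proposition 3.1.** *Let $(\mathcal F,\mathcal B)\to H$ be a projective family over a complex variety. Suppose that its generic fibre is a log CY pair with volume form $\omega$, and that $m\mu_\omega(v)=\max_i(-v(a_i))$ for all $v$.*

*Then there is a dense open set $H^\circ$, on which the $a_i$ are units, with the following property. For every $K$ and every $\mathbb C$-morphism $h:\operatorname{Spec}K\to H^\circ$, the fibre over $h$ is a log CY pair with volume form $\omega_h$, and*
$$m\mu_{\omega_h}(v)=\max_i\,(-v(h^*a_i))\qquad(v\in\operatorname{Val}(K)).$$

*Proof.* The first assertion follows by spreading out a log resolution. For the formula, take $H$ projective and such that the $a_i$ define a morphism to projective space.

Apply weak semistable reduction with a divisor ([AK, Theorem 2.1, Propositions 4.4 and 5.1]; see also [ALT]). It gives an alteration $T\to H$ and a projective birational model $g:(Y,\Sigma)\to(T,D)$ of the pulled back family such that:

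* $T$ is smooth;
* $g$ is toroidal and flat, with reduced fibres;
* $\Sigma$ contains the poles of $\omega$ on the generic fibre.

By Lemma 2.2(b), we may replace $H$ by $T$, and $K$ by a finite extension over which $h$ lifts. Then $\mu_\omega(v)=v(M_T)$ for a $\mathbb Q$-divisor $M_T$, and the $a_i$ generate $\mathcal O(mM_T)$.

Let $r$ be the weight of $\omega$. View $\omega$ as a rational section of $\mathcal L^{r}$, where $\mathcal L$ is the line bundle $\mathcal O_Y(K_Y+\Sigma-g^*(K_T+D))$. Let $G$ be its divisor. The horizontal part of $G$ is effective, because the generic pair is lc. Choose a dense open $T^\circ\subset T\setminus D$ over which the $a_i$ are units, $G$ is effective and contains no fibre, and the fibres of $g$ are birational to the original ones.

Let $\phi:Z\to T$ be a morphism from a smooth variety. Let $P\subset Z$ be a smooth prime divisor with $\phi(Z\setminus P)\subset T^\circ$. Denote base change by a subscript $Z$. We claim that, after shrinking $Z$ about the generic point of $P$,
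$$r\,\mu_{\phi^*\omega}(\operatorname{ord}_P)=c,\qquad c:=\min\{\operatorname{coeff}_EG_Z: E\subset g_Z^{-1}P\}.\tag{3.1}$$

The morphism $g$ is log smooth and saturated, and these properties are stable under base change (compare [AK, Lemma 6.2]). So $Y_Z$ is toroidal over $(Z,P)$, with boundary $\Sigma_Z$ containing the reduced divisor $g_Z^*P$. Moreover, $\mathcal L_Z$ is its relative log canonical bundle. Let $\theta$ generate $\mathcal O(r(K_Z+P))$. Then $A_\theta(\operatorname{ord}_P)=0$ and
$$A_{(\phi^*\omega)\theta}(w)=A_{Y_Z,\Sigma_Z}(w)+w(G_Z)/r.$$
The pair $(Y_Z,\Sigma_Z)$ is lc and $G_Z\ge c\,g_Z^*P$. So the right side is at least $c/r$ when $w$ restricts to $\operatorname{ord}_P$. Equality holds for a component $E$ attaining the minimum. This proves (3.1).

Put $G'=G-rg^*M_T$. Every vertical prime divisor of $Y$ dominates a divisor of $T$. So (3.1), applied to the prime divisors of $T$, gives $G'\ge0$.

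Suppose that $\operatorname{Supp}G'$ contains the fibre over a closed point $t$. Let $P$ be the exceptional divisor of the blow-up of $t$ (or $t$ itself if $T$ is a curve). Then (3.1) gives $\mu_\omega(\operatorname{ord}_P)>\operatorname{ord}_P(M_T)$, which is false. Hence $\operatorname{Supp}G'$ contains no fibre.

For arbitrary $\phi$, the divisor $G'_Z$ is therefore effective, and its support omits some component of $g_Z^{-1}P$. By (3.1),
$$\mu_{\phi^*\omega}(\operatorname{ord}_P)=\operatorname{ord}_P(\phi^*M_T).$$
Since $T$ is proper, every pair $(h,\operatorname{ord}_P)$ arises from such a $\phi$. ∎

Take $h$ to map to the generic point, and use (Q1). For every extension $K'/K$ we obtain
$$\mu_{\omega_{K'}}(v')=\mu_\omega(v'|_K),\tag{3.2}$$
where $\mu_\omega$ is defined to be zero on the trivial valuation.

**Lemma 3.2.** *Let $e$ be the degree over $K$ of the algebraic closure of $K$ in $K'$. If $m$ is an adjunction index of $(F,B)_{K'}$, then $em$ is an adjunction index of $(F,B)$.*

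*Proof.* Linear triviality descends along field extensions, so $(F,B)$ has a volume form $\omega$ of weight $m$. By (3.2), there are $a_i\in K'$ with $m\mu_\omega(v'|_K)=\max_i(-v'(a_i))$. It suffices to treat two cases.

Suppose $e=1$. Taking $v'$ trivial on $K$ shows that the $a_i$ have no poles on a normal projective $K$-model of $K'$. So they lie in $K$, and $m\mu_\omega$ is free.

Suppose $K'/K$ is finite, and fix $v$. A general $\mathbb C$-linear combination $a$ of the $a_i$ satisfies $v'(a)=-m\mu_\omega(v)$ for each of the finitely many extensions $v'$ of $v$. The norm of $a$ lies in $H^0(em\mu_\omega)$ and has value $-em\mu_\omega(v)$ at $v$. Apply Lemma 2.2(a). ∎

**Proposition 3.3.** *Fix $d,r,e$. Consider the log CY pairs $(F,B)$, over all fields $K$, such that $\dim F=d$, $r(K_F+B)\sim0$, and $F$ has a projective embedding over $K$ of degree at most $e$. These pairs have a common adjunction index.*

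*Proof.* The linear span of $F$ has dimension less than $d+e$. Adjunction on a general curve section gives $\deg B\le(d-1)e+2$. Write $B=\sum_{j=1}^r\frac jrD_j$, where the $D_j$ are reduced and have no common components. Then $(F,D_1,\dots,D_r)$ is a $K$-point of a fixed finite union $\mathcal H$ of products of complex Hilbert schemes.

Let $\mathcal S\subset\mathcal H$ be the set of scheme points whose fibre is a log CY pair of this form with $r(K+B)\sim0$. These conditions are insensitive to field extension, so our $K$-points map into $\mathcal S$.

Let $H$ be an irreducible component of the closure of $\mathcal S$. We check that its generic point lies in $\mathcal S$. Over a dense open subset of $H$, the fibres are normal and geometrically integral, and there is a simultaneous log resolution. After shrinking further, the sheaf $\mathcal O(r(K+\mathcal B))$ is flat and restricts to the corresponding reflexive sheaf on each fibre.

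By semicontinuity, this sheaf has a nonzero section on the generic fibre. It has degree zero, so it is trivial there. Discrepancies are then constant over a dense open set, so the generic fibre is lc.

By (Q1) and Proposition 3.1, one adjunction index serves all $K$-points of a dense open subset of $H$. Noetherian induction finishes the proof. ∎

**Corollary 3.4.** *Fix $d$, $\epsilon>0$ and $\Phi$. Consider the log CY pairs $(F,B)$ with coefficients in $\Phi$ such that $F$ is an $\epsilon$-lc Fano variety of dimension at most $d$. These pairs have a common adjunction index.*

The pair $(F,B)$ need not be klt.

*Proof.* We may assume $\dim F=d$. By (Q3), $qB$ is integral for a fixed $q$. Let $s$ be the order of $q(K_F+B)$ in $\operatorname{Cl}(F_{\bar K})$. The associated cyclic cover is quasi-étale of degree $s$. So it is an $\epsilon$-lc Fano variety of volume $s(-K_F)^d$. With $l$ and $V$ as in (Q2), this gives $s\le l^dV$. Apply Proposition 3.3 to the embedding by $|-lK_F|$. ∎

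## 4. Proof of Theorem A

**Proposition 4.1.** *Given $d,\Phi,m$, there is a DCC set $\Psi\subset[0,1]\cap\mathbb Q$ with the following property. Let $(F,B)$ be a log CY pair over $K$ of dimension at most $d$, with coefficients in $\Phi$. Let $g:F\to Y$ be a contraction over $K$ whose generic fibre has adjunction index $m$.*

*Then there is a nonempty collection of log CY pairs $(Y,B_a)$ with coefficients in $\Psi$ such that every multiple of $m$ that is an adjunction index of all the $(Y,B_a)$ is an adjunction index of $(F,B)$.*

*Proof.* Put $K'=K(Y)$. Let $\sigma$ be a volume form of weight $m$ of the generic fibre of $g$. Let $\omega$ be a volume form of $(F,B)$ of weight $r$ divisible by $m$. Then $\omega=\sigma^{r/m}\tau$ for a form $\tau$ on $K'/K$.

Fix $\theta$ of weight $r$ on $K/\mathbb C$. For $u\in\operatorname{Val}(K')$, put
$$\alpha(u)=\min_{w|_{K'}=u}A_{\omega\theta}(w)=A_{\tau\theta}(u)+\mu_\sigma(u).$$
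Taking the minimum in (2.1) in two stages gives
$$\mu_\omega(v)=\min_{u|_K=v}\alpha(u)-A_\theta(v).\tag{4.1}$$

Choose a morphism $h:Y'\to Z$ of smooth projective complex models of $K'$ and $K$ such that:

* the generic fibre of $h$ maps onto $Y$ by a birational morphism;
* $m\mu_\sigma$ is given by a base point free divisor $M'$ on $Y'$;
* $C=-\frac1r\operatorname{div}(\tau\theta)-\frac1mM'$ has simple normal crossing (snc) support.

Then $\alpha=A_{Y',C}$. For $0\ne a\in H^0(m\mu_\sigma)$, set
$$D_a=M'+\operatorname{div}a\ge0,\qquad \tau_a=a^{-r/m}\tau,\qquad B_a=-\tfrac1r\operatorname{div}_Y\tau_a.$$
The divisor $B_a$ does not depend on the choice of $\omega$ or $r$, and $K_Y+B_a\sim_{\mathbb Q}0$. We have
$$A_{\tau_a\theta}(u)=\alpha(u)-u(D_a)/m=A_{Y',\,C+D_a/m}(u).\tag{4.2}$$

*The boundaries $B_a$.* Let $Q$ be a prime divisor on $Y$. Then $\alpha(\operatorname{ord}_Q)$ is the lc threshold of $g^*Q$ with respect to $(F,B)$ over the generic point of $Q$. It is at most one, since $B\ge0$. By (4.2), the coefficient of $Q$ in $B_a$ lies in
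$$1-\alpha(\operatorname{ord}_Q)+\tfrac1m\mathbb Z_{\ge0}.$$
By (Q3), these numbers lie in a DCC set of nonnegative rationals depending only on $d,\Phi,m$. Let $\Psi$ be its intersection with $[0,1]$.

Call $a$ *admissible* if $(Y,B_a)$ is lc. Our collection is indexed by the admissible $a$. Since $(F,B)$ is lc, $\alpha(u)\ge0$ whenever $u$ is trivial on $K$. So $(Y',C)$ is sub-lc on the generic fibre of $h$. By Bertini's theorem and (4.2), a general $a$ is admissible.

*The moduli parts.* We claim that
$$\mu_\omega(v)=\max_{a\text{ admissible}}\mu_{\tau_a}(v)\quad\text{for every }v.\tag{4.3}$$
The inequality $\ge$ follows from (4.1) and (4.2).

For the converse, fix $v=\operatorname{ord}_P$. Choose the models so that $P\subset Z$ and $\operatorname{Supp}C\cup h^{-1}P$ is snc. Let $t=\min_{u|_K=v}\alpha(u)$. Then $(Y',C+th^*P)$ is sub-lc over $\operatorname{Spec}\mathcal O_{Z,P}$. By Bertini's theorem, so is $(Y',C+th^*P+D_a/m)$ for general $a$. Such an $a$ is admissible and satisfies $\mu_{\tau_a}(v)\ge\mu_\omega(v)$. This proves (4.3).

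*Conclusion.* Let $n$ be a multiple of $m$ that is an adjunction index of every $(Y,B_a)$. Choose one admissible $a$ and a volume form $\tau'$ of $(Y,B_a)$ of weight $n$. Then $(a\sigma)^{n/m}\tau'$ is a volume form of $(F,B)$ of weight $n$, since its $r$-th power lies in $K^*\omega^n$. So we may take $r=n$ above.

Every $n\mu_{\tau_a}$ with $a$ admissible is then free. By (4.3), $H^0(n\mu_{\tau_a})\subset H^0(n\mu_\omega)$, and for each $v$ one of these subspaces contains an element of value $-n\mu_\omega(v)$. By Lemma 2.2(a), $n\mu_\omega$ is free. ∎

**Proposition 4.2.** *Given $d$ and $\Phi$, there are $\epsilon>0$ and a DCC set $\Phi'\subset[0,1]\cap\mathbb Q$ with the following property. Let $(F,B)$ be a uniruled log CY pair over $K$ of dimension $d$, with coefficients in $\Phi$. Then it is crepant birational over $K$ to a log CY pair $(F',B')$ such that:*

* *the coefficients of $B'$ lie in $\Phi'$;*
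* *there is a contraction $F'\to Y$ with $\dim Y<d$ whose generic fibre is an $\epsilon$-lc Fano variety.*

*Proof.* Let $I$ be as in (Q4), and put $\Phi'=\Phi\cup\{0,\frac1I,\frac2I,\dots,1\}$. After a dlt modification, $F$ is $\mathbb Q$-factorial and klt, and the coefficients lie in $\Phi'$.

*Step 1: we may assume $B\ne0$.* Suppose $B=0$. The maximal rationally chain connected fibration of $F_{\bar K}$ is proper over an open subset of its base [Ko, IV.5]. Its general fibre $G$ is klt of positive dimension, with $K_G=K_F|_G\sim_{\mathbb Q}0$. A rationally chain connected klt variety is rationally connected [HM]. So $IK_G\sim0$ by (Q4).

Since $G$ is uniruled and $K_G\sim_{\mathbb Q}0$, it is not canonical. Restrict a log resolution of $F$ to $G$. We find an exceptional divisor $E$ over $F$ with $A_{F,0}(E)<1$ and $A_{F,0}(E)\in\frac1I\mathbb Z$. Extracting $E$ gives a nonzero crepant boundary with coefficient in $\Phi'$.

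*Step 2: a gap.* There is $\epsilon\in(0,1)$, depending only on $d$ and $\Phi'$, such that $A_{F,B}(E)<\epsilon$ implies $A_{F,B}(E)=0$ (compare [Bi19]).

Otherwise, there would be a sequence of such pairs with divisors whose log discrepancies $a_i$ strictly decrease to zero. Extract these divisors, by applying (Q5) to $(F,(1-\delta)B)$ for small $\delta>0$. We get log CY pairs with coefficients in the DCC set $\Phi'\cup\{1-a_i\}$, in which infinitely many values occur. This contradicts (Q3).

*Step 3.* Let $\pi:F_1\to F$ be a $\mathbb Q$-factorial model extracting exactly the finitely many divisors with $A_{F,0}(E)<\epsilon$. By Step 2, they are lc places of $(F,B)$. So the crepant boundary $B_1$ is nonzero and has coefficients in $\Phi'$.

We have $\pi^*K_F-K_{F_1}\ge0$. Hence every divisor $E$ exceptional over $F_1$ satisfies $A_{F_1,0}(E)\ge A_{F,0}(E)\ge\epsilon$. Thus $F_1$ is $\epsilon$-lc.

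The divisor $K_{F_1}\equiv-B_1$ is not pseudo-effective. So a $K_{F_1}$-MMP ends with a Mori fibre space $F'\to Y$. This MMP preserves the $\epsilon$-lc property, and it is crepant for $K_{F_1}+B_1\sim_{\mathbb Q}0$. ∎

**Theorem 4.3.** *There is $m=m(d,\Phi)$ with the following property. Let $(F,B)$ be a log CY pair over $K$ of dimension at most $d$, with coefficients in $\Phi$. Then the MRC quotient of $F$ has a projective model $R$ over $K$ with canonical singularities and $K_R\sim_{\mathbb Q}0$. If $n$ is an adjunction index of $(R,0)$, then $\operatorname{lcm}(m,n)$ is an adjunction index of $(F,B)$.*

*Proof.* Any two such models $R$ are crepant birational, so the choice does not matter. We use induction on $d$.

Suppose that $F$ is not uniruled. Then the canonical divisor of every $\mathbb Q$-factorial model is pseudo-effective [BDPP]. So no such crepant model has a nonzero effective boundary. By (Q5), $B=0$ and $F$ is canonical. We take $R=F$.

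Suppose that $F$ is uniruled, and take $(F',B')\to Y$ as in Proposition 4.2. By Corollary 3.4, its generic fibre has an adjunction index $m_1=m_1(d,\Phi)$. Proposition 4.1 gives pairs $(Y,B_a)$ with coefficients in a DCC set $\Psi=\Psi(d,\Phi)$.

Klt Fano varieties are rationally connected [Zh, HM]. So $F$ and $Y$ have the same MRC quotient [GHS]. By induction, $R$ exists, and $\operatorname{lcm}(m(d-1,\Psi),n)$ is an adjunction index of every $(Y,B_a)$. By Proposition 4.1, we may take
$$m(d,\Phi)=\operatorname{lcm}\big(m_1,\ m(d-1,\Psi),\ m(d-1,\Phi)\big).\qquad∎$$

If $F$ is rationally connected, then $R=\operatorname{Spec}K$, which has adjunction index $1$. This proves Theorem A.

## 5. Boundaries on the base and on lc centres

**Proof of Corollary B.** Let $m\ge2$ work in Theorem A for all $d\le n$. Take a volume form $\omega$ of weight $m$. Take $\theta=\theta_0^m$, where $K_Z=\operatorname{div}\theta_0$, and let $N$ be as in (2.2).

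Choose a resolution $\pi:Z'\to Z$ on which $m\mu_\omega$ is given by a base point free divisor $M'$, and such that
$$C=\pi^*N-K_{Z'}-M'/m$$
has snc support. By (2.2), $A_{Z',C}(v)=\min_{w|_K=v}A_{X,B}(w)$. So $(Z',C)$ is sub-lc. It is sub-klt if all lc centres of $(X,B)$ dominate $Z$.

The divisor $\pi_*C$ is the discriminant. It is effective, and its coefficients lie in a fixed DCC set by (Q3).

Let $D=M'+\operatorname{div}a$ for a general $a\in H^0(m\mu_\omega)$, and put $\Delta=\pi_*(C+D/m)$. Then
$$m(K_Z+\Delta)=mN+\operatorname{div}a,\qquad \pi^*(K_Z+\Delta)=K_{Z'}+C+D/m.$$
The first equality gives the linear equivalence. The second, with Bertini's theorem, gives the assertions on singularities. The only new coefficient is $1/m$. ∎

**Proof of Corollary C.** We first find an lc place $E$ with centre $W$ such that the generic fibre of $E\to W$ is geometrically integral and rationally connected. If $W$ is a divisor, take $E=W$. Otherwise we use the standard tie-breaking argument.

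Replace $X$ temporarily by an affine neighbourhood of the generic point of $W$ carrying a klt pair $(X,\Gamma)$. Take a log resolution $\pi$ of $B$, $\Gamma$ and the ideal of $W$, with snc divisor $\sum E_j$. We may assume that this divisor supports an effective $\pi$-antiample divisor and contains an lc place with centre $W$. After shrinking, every $\pi(E_j)$ contains $W$.

Put $a_j=A_{X,B}(E_j)$ and $\gamma_j=A_{X,\Gamma}(E_j)>0$. Let $J$ be the divisor defined by the pullback of the ideal of $W$. Since $-J$ is $\pi$-nef, there is a $\mathbb Q$-divisor $Q=\sum q_jE_j$ arbitrarily close to $J$ such that all $q_j>0$, $-Q$ is ample, and the ratios $\gamma_j/q_j$ are distinct.

Among the $j$ with $a_j=0$, the least ratio occurs at a component $E=E_0$ of $J$. Its centre is $W$. Rescale $Q$ so that $q_0=\gamma_0$. Choose a general effective $H'\sim_{\mathbb Q}-Q$, and write $H'+Q=\pi^*H$. For small rational $\delta>0$, put
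$$B_\delta=(1-\delta)B+\delta\Gamma.$$
Then $(X,B_\delta)$ is klt. The log discrepancy of $E_j$ for $B_\delta+\delta H$ is $(1-\delta)a_j+\delta(\gamma_j-q_j)$. So $(X,B_\delta+\delta H)$ is lc, and $E$ is its only lc place.

By [BCHM], there is a birational morphism $Y\to X$ whose only exceptional divisor is $E$, with $-E$ relatively ample. Let $B_{\delta,Y}$ be the strict transform of $B_\delta$. The pair $(Y,E+B_{\delta,Y})$ is plt, and
$$K_Y+E+B_{\delta,Y}\sim_{\mathbb Q,X}\delta\gamma_0E$$
is relatively antiample. Moreover, $E$ is the whole preimage of $W$, so $E\to W$ has connected fibres. By adjunction, its generic fibre is a klt log Fano variety, hence rationally connected [Zh, HM].

Return to the original $X$, and take a dlt modification of $(X,B)$ on which $E$ appears. Divisorial adjunction gives an lc pair $(E,B_E)$ with coefficients in a DCC set depending only on $\Phi$. The map $E\to W^\nu$ is a contraction, and $K_E+B_E$ is $\mathbb Q$-linearly equivalent to the pullback of $(K_X+B)|_{W^\nu}$. If $W$ is minimal, every lc centre of $(E,B_E)$ dominates $W$. Apply Corollary B. ∎

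## 6. Proof of Theorem D

Let $Y$ be a projective variety of dimension at least two, with canonical singularities and $K_Y\sim0$.

* $Y$ is *irreducible Calabi–Yau* if no quasi-étale cover has a nonzero reflexive $p$-form with $0<p<\dim Y$.
* $Y$ is *irreducible symplectic* if a symplectic form on its smooth locus generates the algebra of reflexive forms on every quasi-étale cover.

Both classes are closed under quasi-étale covers, and their members have stable tangent sheaf [GKP, §8]. We use two more theorems.

* **(Q6)** [HP]. A projective klt variety with $K\equiv0$ has a quasi-étale cover $Y_0\times Y_1\times\dots\times Y_s$, where $Y_0$ is abelian and the other $Y_i$ are irreducible factors.
* **(Q7)** [EFGMS, Theorem C]. In each dimension, there is a common adjunction index for the varieties that are geometrically abelian, and for those that are geometrically primitive symplectic with given $b_2$. This includes K3 surfaces.

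The sections in (Q7) come from a bounded power of the Hodge bundle on the period space. So the result applies to our normalisation of $\mathbf M$.

Fix $k$ as in Theorem D. Let $\mathcal R_n$ be the class of projective varieties $R$, over all fields $K$, such that $\dim R\le n$, $R$ is canonical, $K_R\sim_{\mathbb Q}0$, and $R_{\bar K}$ has a cover as in (Q6) with $\dim Y_i\le k$ for $i\ge1$.

An open subgroup of a product of fundamental groups contains a product of open subgroups. So every quasi-étale cover of $\prod Y_i$ is dominated by a product $\prod Y_i'$ of quasi-étale covers. In particular, $\mathcal R_n$ is closed under quasi-étale covers.

**Proposition 6.1.** *Under the hypothesis of Theorem D, the class $\mathcal R_n$ has a common adjunction index.*

*Proof.* We use induction on $n$. Let $R\in\mathcal R_n$ be defined over $K$.

*Step 1: a cover.* Over $K_1=K(R)$, the smooth locus $U$ of $R$ has a rational point. Hence
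$$\pi_1(U_{K_1})=\pi_1(U_{\bar K_1})\rtimes\operatorname{Gal}(\bar K_1/K_1).$$
The first factor is topologically finitely generated. So the subgroup defining the product cover contains an open characteristic subgroup $\Pi$. The subgroup $\Pi\rtimes\operatorname{Gal}(\bar K_1/K_1)$ defines a geometrically integral quasi-étale cover $R'\to R_{K_1}$. Geometrically, this cover factors through $\prod Y_i$.

*Step 2: $R'$ has an adjunction index $m'$ depending only on $n$ and $k$.* If $s=0$, then $R'$ is geometrically abelian and (Q7) applies. So suppose $s\ge1$.

Over $\bar K_1$, let $g:R'\to Y$ be the Stein factorisation of the projection to $\prod_{i\ne1}Y_i$. It is equidimensional. Its geometric generic fibre is a quasi-étale cover of $Y_1$, and $Y$ is a quasi-étale cover of $\prod_{i\ne1}Y_i$.

The product structure gives $T_{R'}=\mathcal O^q\oplus\mathcal E_1\oplus\dots\oplus\mathcal E_s$. Pull back to a product cover $\prod Y_i'$ of $R'$. For $i\ge1$, stability shows that $T_{Y_i'}$ is simple and that $Y_i'$ has no nonzero vector fields or reflexive one-forms. By the Künneth formula,
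$$\operatorname{End}(T_{R'})=\operatorname{Mat}_q(\bar K_1)\times\bar K_1^{\,s}.$$
The Galois group permutes the at most $n$ primitive central idempotents of this algebra. So $\mathcal E_1$ is defined over an extension $K_2/K_1$ of degree at most $n$.

The sheaf $\mathcal E_1$ determines the general fibres of $g$. These determine $g$, because the base of an equidimensional contraction is the normalised closure of the locus of general fibres in the Chow variety. Thus $g$ descends to $K_2$.

Apply Proposition 4.1 to $g$. The generic fibre has a bounded adjunction index by hypothesis. All the $B_a$ vanish, since $K_Y\sim0$, and $Y\in\mathcal R_{n-1}$. Induction gives a bounded adjunction index for $R'_{K_2}$. Lemma 3.2 then gives $m'$.

*Step 3: descent to $R$.* Let $r$ be the order of $K_R$. Volume forms of $R_{K_1}$ pull back to volume forms of $R'$. By Lemma 2.2(b), $\operatorname{lcm}(r,m')$ is an adjunction index of $R_{K_1}$. By Lemma 3.2 with $e=1$, it is an adjunction index of $R$.

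*Step 4: $r$ divides $m'$.* Identify $\bar K$ with $\mathbb C$, to obtain a complex variety $R_0$ with a volume form $\omega$ of minimal weight $r$. Over $\mathbb C(t)$, form the cyclic cover $\tilde R$ of $(R_0)_{\mathbb C(t)}$ on which $t\omega$ has an $r$-th root $\rho$. It is quasi-étale, and it is geometrically integral because $r$ is minimal.

Thus $\tilde R\in\mathcal R_n$, and $\rho$ is a volume form of weight one. By Step 3 applied to $\tilde R$, the function $m'\mu_\rho$ is free. In particular, it takes an integer value at $\operatorname{ord}_{t=0}$. On the other hand, $\mu_\omega=0$ for the constant family. So Lemma 2.2(b) gives
$$\mu_\rho(\operatorname{ord}_{t=0})=\mu_{t\omega}(\operatorname{ord}_{t=0})=1/r.$$
Hence $r$ divides $m'$. ∎

**Proposition 6.2.** *Fix $n$ and $e$. Consider the canonical projective $n$-folds $R$, over all fields $K$, with $K_R\sim0$ and $H^1(\mathcal O_R)=0$. Suppose that $R_{\bar K}$ is birational to a canonical projective variety $R_0$ of degree at most $e$ with $K_{R_0}\sim0$. Such $R$ have a common adjunction index.*

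*Proof.* By Lemma 3.2, we may make finite extensions of $K$ of bounded degree. Replace $R$ by a crepant terminal model.

The $R_0$ form a bounded family, so they have resolutions $\tilde R_0$ with bounded $b_2$. Comparing discrepancies shows that every prime divisor of $R_0$ appears on $R_{\bar K}$, and that every prime divisor of $R_{\bar K}$ appears on $\tilde R_0$. So $\operatorname{Cl}(R_{\bar K})$ is a quotient of $\operatorname{Pic}(\tilde R_0)=\operatorname{NS}(\tilde R_0)$. It is therefore finitely generated of bounded rank.

Finite subgroups of $\mathrm{GL}_b(\mathbb Z)$ have order bounded in terms of $b$. So after a bounded extension, the Galois group acts trivially on $\operatorname{Cl}(R_{\bar K})\otimes\mathbb Q$.

Let $H$ be a hyperplane section of $R_0$, and let $H_R$ be its pullback to $R_{\bar K}$. Then $R_0$ is the Proj of the section ring of $H_R$. The sum of the conjugates of $H_R$ is defined over $K$ and is $\mathbb Q$-linearly equivalent to a multiple of $H_R$. Hence $R_0$ descends to a $K$-variety birational to $R$, and the class of $H$ is Galois invariant up to torsion.

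The torsion of $\operatorname{Pic}(R_0)\subset H^2(R_0,\mathbb Z)$ is bounded. So the class of a bounded multiple of $H$ is invariant. This class is represented by a line bundle over $K(R)$, where $R_0$ has a rational point. Apply Proposition 3.3 over $K(R)$, and then Lemma 3.2. ∎

The main assertion of Theorem D follows from Theorem 4.3 and Proposition 6.1. Two-dimensional irreducible factors are crepant birational to K3 surfaces, so (Q7) gives part (1). Proposition 6.2 and (Q7) give part (2). ∎

## 7. Proof of Theorem E

Examples in [BFMT] show that the Hodge line of an abstract variation of Calabi–Yau type need not be semiample. We realise such a failure by a family of curves. The dihedral covers used below were studied in [El, AP].

### 7.1. The fibres

Let $C$ be a curve of genus two, and let $\eta\in\operatorname{Pic}^0(C)$ have order five. By Riemann–Roch, $|K_C+j\eta|$ consists of a single divisor $D_j$ whenever $5\nmid j$. The sub-pair $(C,-D_1)$ is sub-klt, and
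$$5(K_C-D_1)\sim0,\qquad h^0(C,D_1)=1.$$
The second equality is Kawamata's rank one condition.

Let $\tilde C\to C$ be the étale cyclic cover defined by $\eta$, and let $\sigma$ generate its Galois group. Then
$$H^0(K_{\tilde C})=H^0(K_C)\oplus\bigoplus_{j=1}^4\mathbb C\xi_j.$$
Here $\sigma^*\xi_j=\zeta^j\xi_j$ for a primitive fifth root of unity $\zeta$, and $\operatorname{div}\xi_j$ is the pullback of $D_j$. The form $\omega=\xi_1^5$ descends to a volume form of $(C,-D_1)$.

### 7.2. Real multiplication

The hyperelliptic involution $\iota$ acts by $-1$ on $H_1(C,\mathbb Z)$. So it lifts to an involution $\iota$ of $\tilde C$ that has a fixed point and satisfies $\iota\sigma\iota=\sigma^{-1}$. Put $C'=\tilde C/\iota$. The forms
$$s_j=\xi_j+\iota^*\xi_j\qquad(j=1,2)$$
are a basis of $H^0(K_{C'})$.

Since $\tilde C\to C'$ is ramified, $J(C')$ embeds in $J(\tilde C)$ as the identity component of the fixed locus of $\iota$. The self-adjoint endomorphism $\sigma+\sigma^{-1}$ preserves $J(C')$ and acts on $s_j$ by $\zeta^j+\zeta^{-j}$. Thus $J(C')$ is a principally polarised abelian surface with real multiplication by the ring of integers of $\mathbb Q(\sqrt5)$.

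After adding a level structure, $J(C')$ defines a point of a smooth Hilbert modular surface $\mathcal H=\Gamma\backslash\mathbb H^2$ carrying a universal family. The Hodge bundle of $\mathcal H$ splits into eigenlines $\mathcal L_1\oplus\mathcal L_2$, and $s_j$ spans $\mathcal L_j$. We need the classical vanishing
$$H^0(\mathcal H,\mathcal L_1^k)=0\qquad(k>0);\tag{7.1}$$
see [vdG, Chapter I, §6].

We recall its proof. A section is a Hilbert modular form $\varphi(z_1,z_2)$ of weight $(k,0)$. The weight is not parallel, so $\varphi$ is a cusp form. Hence $|\varphi|^2(\operatorname{Im}z_1)^k$ attains its maximum, say at $(z_1^0,z_2^0)$. By the maximum principle, $\varphi(z_1^0,\cdot)$ is constant. It tends to zero as $\operatorname{Im}z_2\to\infty$. So the maximum is zero.

**Lemma 7.1.** *As $(C,\eta)$ varies, the surfaces $J(C')$ fill a Zariski dense subset of $\mathcal H$.*

*Proof.* The cotangent space of $\mathcal H$ is $\mathcal L_1^2\oplus\mathcal L_2^2$. The cotangent space of the deformation space of $C$ is $H^0(2K_C)$. By the usual formula for the derivative of periods, the codifferential sends $s_j^{\otimes2}$ to a nonzero multiple of
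$$\operatorname{tr}_{\tilde C/C}(s_j^2)=10\,\xi_j\cdot\iota^*\xi_j.$$
This quadratic differential on $C$ has divisor $D_j+\iota D_j$. So it suffices to show that $D_1+\iota D_1\ne D_2+\iota D_2$.

Suppose equality holds, and write $D_1=x+y$. The divisor $D_2$ is not linearly equivalent to $D_1$, $\iota D_1$ or $K_C$. So, after possibly exchanging $x$ and $y$, we have $D_2=x+\iota y$. Then $\eta\sim D_2-D_1=\iota y-y$, and therefore $K_C+\eta\sim2\iota y$. This forces $D_1=2\iota y$. Hence $y=\iota y$ and $\eta=0$, a contradiction. ∎

### 7.3. The moduli part

By Lemma 7.1, there is a family of all the above data over a surface whose classifying map to $\mathcal H$ is dominant. Let $K$ be the function field of this surface. Let $p:T\to\mathcal H$ be the normalisation of $\mathcal H$ in $K$. Then $p$ is finite, and $s_1$ is a rational section of $p^*\mathcal L_1$.

**Lemma 7.2.** *For every prime divisor $P\subset T$, we have $\mu_\omega(\operatorname{ord}_P)=\operatorname{ord}_P(s_1)$.*

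*Proof.* Near a general point of $P$, let $z$ be an equation of $P$ and let $\theta$ generate the canonical bundle. By (2.1), $1+\mu_\omega(\operatorname{ord}_P)$ is the lc threshold of $z$ for the sub-pair defined by $\omega\theta^5$ on a proper model of the family.

The generic fibre is sub-klt. So this threshold is the supremum of the $c$ for which $|z|^{-2c}|\omega\theta^5|^{2/5}$ is integrable over a small neighbourhood of the chosen point.

The forms $\xi_1$ and $\iota^*\xi_1$ are orthogonal and have the same norm. Hence on each smooth fibre
$$\int_C|\omega|^{2/5}=\frac15\int_{\tilde C}|\xi_1|^2=\frac15\int_{C'}|s_1|^2.$$
The last integral is the squared Hodge norm of $s_1$. The Hodge metric of $\mathcal L_1$ is smooth and positive on all of $\mathcal H$. So this integral is comparable to $|z|^{2\operatorname{ord}_P(s_1)}$. By Fubini's theorem, the threshold equals $1+\operatorname{ord}_P(s_1)$. ∎

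For a sub-klt generic fibre satisfying the rank one condition, the moduli b-divisor descends to a nef divisor on every sufficiently high model [Am04, Theorem 0.2]. Choose such a smooth projective model $S$ of $K$ that dominates a compactification of $T$. Thus $\mu_\omega(v)=v(M_S)$ for all $v$, and $M_S$ is nef.

Suppose that $kM_S+\operatorname{div}a\ge0$ for some $k>0$ and $a\in K^*$. By Lemma 7.2, $as_1^k$ is a regular section of $p^*\mathcal L_1^k$ on the normal surface $T$. Its norm is a nonzero section of $\mathcal L_1^{k\deg p}$. This contradicts (7.1). Therefore $\kappa(S,M_S)=-\infty$.

### 7.4. The threefold

Let $f:X\to S$ be a smooth projective model of the family of curves $C$. Fix a rational two-form $\theta$ on $S$, put $K_S=\operatorname{div}\theta$, and define
$$\Delta=f^*(K_S+M_S)-\tfrac15\operatorname{div}(\omega\theta^5).$$
After blowing up $X$, we may assume that $\Delta$ has snc support. We have $K_X+\Delta\sim_{\mathbb Q}f^*(K_S+M_S)$, and $\Delta$ restricts to $-D_1$ on the generic fibre. By (2.2),
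$$\min_{w|_K=v}A_{X,\Delta}(w)=A_{S,0}(v)>0.\tag{7.2}$$
So $(X,\Delta)$ is sub-klt and its discriminant on $S$ is zero. In particular, $\mathcal O_S\subset f_*\mathcal O_X(\lceil-\Delta\rceil)$.

Conversely, let $a\ne0$ be a section of $\mathcal O_X(\lceil-\Delta\rceil)$ over $f^{-1}U$, where $U\subset S$ is open. Since $h^0(C,D_1)=1$, we have $a\in K$. Over $U$, the divisor $\Delta-\operatorname{div}a$ is at most the fractional part of $\Delta$. So $(X,\Delta-\operatorname{div}a)$ is sub-klt over $U$.

For a prime divisor $P\subset U$, take $w$ attaining the minimum in (7.2) for $v=\operatorname{ord}_P$. Then
$$0<A_{X,\Delta}(w)+w(a)=1+\operatorname{ord}_P(a).$$
So $a$ is regular on $U$. Hence $f_*\mathcal O_X(\lceil-\Delta\rceil)=\mathcal O_S$.

Finally, $K_X+\Delta\sim_{\mathbb Q}f^*(K_S+B)$ implies $B\sim_{\mathbb Q}M_S$. So $B$ cannot be effective. This proves Theorem E. ∎

## References

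* [ABB+] K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu, X. Wang, *Moduli of boundary polarized Calabi–Yau pairs*, arXiv:2307.06522.
* [AK] D. Abramovich, K. Karu, *Weak semistable reduction in characteristic 0*, Invent. Math. 139 (2000).
* [ALT] K. Adiprasito, G. Liu, M. Temkin, *Semistable reduction in characteristic 0*, arXiv:1810.03131.
* [Am04] F. Ambro, *Shokurov's boundary property*, J. Differential Geom. 67 (2004).
* [Am05] F. Ambro, *The moduli b-divisor of an lc-trivial fibration*, Compos. Math. 141 (2005).
* [AP] A. Albano, G. P. Pirola, *Dihedral monodromy and Xiao fibrations*, Ann. Mat. Pura Appl. 195 (2016).
* [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
* [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
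* [BFMT] B. Bakker, S. Filipazzi, M. Mauri, J. Tsimerman, *Baily–Borel compactifications of period images and the b-semiampleness conjecture*, arXiv:2508.19215.
* [Bi19] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. 190 (2019).
* [Bi21] C. Birkar, *Singularities of linear systems and boundedness of Fano varieties*, Ann. of Math. 193 (2021).
* [Bi23] C. Birkar, *Singularities on Fano fibrations and beyond*, arXiv:2305.18770.
* [EFGMS] P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, *Boundedness of some fibered K-trivial varieties*, arXiv:2507.00973.
* [El] J. Ellenberg, *Endomorphism algebras of Jacobians*, Adv. Math. 162 (2001).
* [FFL] O. Fujino, T. Fujisawa, H. Liu, *Fundamental properties of basic slc-trivial fibrations, II*, arXiv:1808.10604.
* [Fi] S. Filipazzi, *On a generalized canonical bundle formula and generalized adjunction*, Ann. Sc. Norm. Super. Pisa 21 (2020).
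* [Fu99] O. Fujino, *Applications of Kawamata's positivity theorem*, Proc. Japan Acad. Ser. A 75 (1999).
* [Fu15] O. Fujino, *Some remarks on the minimal model program for log canonical pairs*, arXiv:1309.3015.
* [Fu18] O. Fujino, *Fundamental properties of basic slc-trivial fibrations*, arXiv:1804.11134.
* [FX] S. Filipazzi, F. Xu, *On the boundedness of elliptic Calabi–Yau 4-folds*, arXiv:2607.27048.
* [GHS] T. Graber, J. Harris, J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).
* [GKP] D. Greb, S. Kebekus, T. Peternell, *Singular spaces with trivial canonical class*, Adv. Stud. Pure Math. 70 (2016).
* [HLS] Z. Hu, K. Liu, Y. Shen, *Semiampleness of Hodge line bundles and b-semiampleness of the moduli part*, arXiv:2611.12744.
* [HM] C. Hacon, J. McKernan, *On Shokurov's rational connectedness conjecture*, Duke Math. J. 138 (2007).
* [HMX] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).
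* [HP] A. Höring, T. Peternell, *Algebraic integrability of foliations with numerically trivial canonical bundle*, Invent. Math. 216 (2019).
* [Ka] Y. Kawamata, *Subadjunction of log canonical divisors, II*, Amer. J. Math. 120 (1998).
* [Ko] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.
* [Li] Z. Li, *A variant of the effective adjunction conjecture with applications*, arXiv:2007.04107.
* [Lin] J. Lin, *Birational unboundedness of Q-Fano threefolds*, Int. Math. Res. Not. (2003).
* [MN] M. Mustaţă, J. Nicaise, *Weight functions on non-Archimedean analytic spaces and the Kontsevich–Soibelman skeleton*, Algebr. Geom. 2 (2015).
* [OAI] OpenAI, *Uniform indices for semi-log-canonical log Calabi–Yau pairs*, preprint (2026), github.com/openai/math.
* [PS] Yu. Prokhorov, V. Shokurov, *Towards the second main theorem on complements*, J. Algebraic Geom. 18 (2009).
* [vdG] G. van der Geer, *Hilbert modular surfaces*, Springer, 1988.
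* [Zh] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. Reine Angew. Math. 590 (2006).
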